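# A Borel–Weil–Bott theorem for spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the cohomology, in all degrees and as a representation, of every equivariant line bundle on every spherical variety. The multiplicities are the cohomology of an explicit finite complex, whose generators are pairs consisting of a Weyl group element and a face of the moment polytope. This follows from a formula valid for any equivariant sheaf on any projective variety with a reductive group action. For complete quadrics of every dimension, and for all split complete symmetric varieties, the complex is purely combinatorial, with entries $0,\pm1$.

## 1. Introduction

Let $G$ be a connected complex reductive group, with Borel subgroup $B=TU$ and Weyl group $W$. A normal $G$-variety is *spherical* if it has an open $B$-orbit.

Wu [Wu] constructed an instanton complex for holomorphic torus actions and applied it to toric and flag varieties. He proposed using it to study the cohomology of bundles on spherical varieties [Wu, Remark 4.2]. The basic problem is to determine the $G$-modules $H^n(X,L)$ for a line bundle $L$ on a spherical variety $X$. The following results were known.

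* Bott [Bo] solved the problem for flag varieties, and Demazure [De] for toric varieties.
* For general $X$, Brion determined $H^0$ [B1], proved higher vanishing for globally generated bundles on projective $X$ [B2], and bounded the multiplicities [B3].
* Kato [Ka] and Tchoudjem [T1] solved it for group compactifications, and Tchoudjem [T2] for wonderful varieties of minimal rank. Bonala and Dejoncheere [BD] treated horospherical varieties.
* For special line bundles on complete symmetric varieties, Tchoudjem [T3] obtained the Euler characteristic and upper bounds. He obtained the exact answer for two varieties of rank two, one being the variety of complete conics.

The work in the last two items uses Grothendieck–Cousin complexes, as Wu does. Their terms are infinite dimensional, and their differentials are hard to control. To my knowledge no general formula was known, even for complete quadrics. We construct a different complex, which is finite and has explicit differentials.

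### Notation

Let $S$ be the set of simple roots, with Chevalley generators $E_\alpha,F_\alpha$. Fix a dominant weight $\lambda$, let $V=V_\lambda$ be the irreducible module, and put $w\cdot\lambda=w(\lambda+\rho)-\rho$. Write $w\to w'$ if $w'=s_\beta w$ for a positive root $\beta$ and $\ell(w')=\ell(w)+1$.

For a reduced word $w=s_{\alpha_l}\cdots s_{\alpha_1}$ put
$$\theta_w=F_{\alpha_l}^{m_l}\cdots F_{\alpha_1}^{m_1},\qquad m_j=\langle s_{\alpha_{j-1}}\cdots s_{\alpha_1}(\lambda+\rho),\alpha_j^\vee\rangle .$$
This is independent of the word. If $w\to w'$, then $\theta_{w'}=\theta_{w,w'}\theta_w$ for a unique $\theta_{w,w'}\in U(\mathfrak n^-)$. Fix signs $\epsilon(w,w')$ whose product around each Bruhat interval of length two is $-1$. These data define the BGG resolution of $V$ by Verma modules [BGG; Hu, Ch. 6].

For a $\mathfrak g$-module $M$, let $M^{(\nu)}$ be the subspace on which $\mathfrak b$ acts by $\nu$. Applying $\operatorname{Hom}_{\mathfrak g}(-,M)$ to the resolution gives the complex
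$$\mathrm{BGG}^q(M)=\bigoplus_{\ell(w)=q}M^{(w\cdot\lambda)},\qquad d=\sum_{w\to w'}\epsilon(w,w')\,\theta_{w,w'}.$$

### The main theorem

Let $X$ be a projective spherical variety with a very ample $G$-linearized bundle $A$. The *moment polytope* $\Pi$ is the convex hull of the points $\nu/d$, where $d>0$ and $\nu$ is the weight of a $B$-eigensection of $A^d$. For a $B$-stable prime divisor $D$, let $\Pi_D$ be the convex hull of those points whose section does not vanish along $D$. It is a face of $\Pi$, possibly empty.

Let $L$ be any $G$-linearized line bundle. (Every line bundle is linearizable for a finite cover of $G$.) Choose $x_0$ in the open $B$-orbit. Its stabilizer $H\subset G$ acts on $L_{x_0}$ by a character $\chi$. Put
$$W(L,\lambda)=\{w\in W:\ w\cdot\lambda=\chi\ \text{ on }B\cap H\}.$$
These are exactly the $w$ for which $L$ has a rational $B$-eigensection $s_w$ of weight $w\cdot\lambda$. That section is unique up to a scalar. Define
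$$Z_w=\bigcup_{D:\ \operatorname{ord}_D(s_w)<0}\Pi_D .$$
Since $\mathfrak g=\mathfrak h+\mathfrak b$, we can write $\theta_{w,w'}=\sum_j u_jv_j$ with $u_j\in U(\mathfrak h)$ and $v_j\in U(\mathfrak b)$. For $w\to w'$ in $W(L,\lambda)$, set
$$c(w,w')=\sum_j\chi(u_j)\,(w\cdot\lambda)(v_j).\tag{1}$$
Let $C^*(\Pi,Z)$ be the complex of relative cellular cochains over $\mathbb C$. It has one basis vector for each face of $\Pi$ not contained in $Z$.

**Theorem 1.** *The numbers (1) are well defined, and $c(w,w')\ne0$ implies $Z_{w'}\subset Z_w$. Put*
$$\mathcal I^n=\bigoplus_{w\in W(L,\lambda)}C^{\,n-\ell(w)}(\Pi,Z_w).$$
*For $\xi\in C^p(\Pi,Z_w)$, with coboundary $\delta\xi$, put*
$$d(w,\xi)=(w,\delta\xi)+(-1)^p\sum_{w\to w'\in W(L,\lambda)}\epsilon(w,w')\,c(w,w')\,(w',\xi).$$
*Then $d^2=0$, and for every $n$*
$$\operatorname{Hom}_G\big(V_\lambda,H^n(X,L)\big)\cong H^n(\mathcal I).$$

Section 4 extends this to vector bundles and to spherical varieties that are not projective, or not complete.

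**Corollary 2.** (a) *There is a polynomial $R(t)$ with nonnegative coefficients such that*
$$\sum_{w\in W(L,\lambda)}\sum_p t^{\ell(w)+p}\dim H^p(\Pi,Z_w)=\sum_n t^n\,[H^n(X,L):V_\lambda]+(1+t)R(t).$$
(b) *If no root of $G$ lies in the cone spanned by the spherical roots of $X$, then*
$$\operatorname{Hom}_G\big(V_\lambda,H^n(X,L)\big)\cong\bigoplus_{w\in W(L,\lambda)}H^{n-\ell(w)}(\Pi,Z_w).$$

For flag varieties, (b) is Bott's theorem, and for toric varieties it is Demazure's. Its hypothesis also holds for horospherical varieties, group embeddings, and wonderful varieties of minimal rank [T2, §4].

In general the numbers (1) do not vanish. Theorem 4 in §5 evaluates them for complete quadrics and all split complete symmetric varieties. For arbitrary $X$ they are given by the finite computation (1), and I do not claim a product formula.

### The general formula

Let $E$ be a finite-dimensional $G$-module and $\mathbb P(E)$ its space of lines. Choose homogeneous $B$-eigenvectors $f_1,\dots,f_k$ of positive degree generating $\mathbb C[E]^U$. Below, $I$ always denotes a nonempty subset of $\{1,\dots,k\}$, and $f_I=\prod_{i\in I}f_i$. For complexes $M_I$ with compatible maps $M_I\to M_J$ for $I\subset J$, let $\operatorname{Tot}_I M_I$ be the total Čech complex, with $M_I$ in Čech degree $|I|-1$.

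For a closed $G$-subvariety $X\subset\mathbb P(E)$, put $X_I=X\cap\{f_I\ne0\}$. The sections of an equivariant sheaf over $X_I$ form a $\mathfrak g$-module.

**Theorem 3.** *For every such $X$ and every $G$-equivariant quasi-coherent sheaf $\mathcal F$ on $X$,*
$$\operatorname{Hom}_G\big(V_\lambda,H^n(X,\mathcal F)\big)\cong H^n\big(\operatorname{Tot}_I\mathrm{BGG}(\Gamma(X_I,\mathcal F))\big).$$

The sets $X_I$ usually do **not** cover $X$. The theorem holds because a certain space attached to each point of $X$ is weakly contractible. We prove this first, using the gradient flow of Kempf–Ness functions.

## 2. A contractibility theorem

Choose a maximal compact subgroup $K$ such that $K\cap T$ is a maximal torus of $K$. Give $\mathfrak p=i\operatorname{Lie}K$ a $K$-invariant inner product, and regard the closed dominant chamber $\mathfrak a$ as a subset of $\mathfrak p$.

For $a\in\mathfrak a$ we have $Ka=G/P_a$, where $P_a\supset B$ is the parabolic subgroup determined by the walls containing $a$. This defines an action of $G$ on $\mathfrak p$, written $g*\xi$. The map $K\times\mathfrak a\to\mathfrak p$ is proper and surjective. This gives the continuity of the action, and of the maps below that are defined by formulas in $(k,a)$.

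Give all $G$-modules $K$-invariant Hermitian norms. For a vector $v\ne0$, define $\mu(v)\in\mathfrak p$ by $(\mu(v),\eta)=\langle\eta v,v\rangle/|v|^2$. If $v$ is a highest weight vector, then $\mu(v)$ is its weight. For $y\in\mathbb P(E)$ with lift $\hat y$, put $m(y)=-\mu(\hat y)$.

Let $f_i$ have degree $d_i$ and weight $d_ia_i$, and put
$$Q(y)=\operatorname{conv}\{a_i: f_i(y)\ne0\}\subset\mathfrak a .$$
If $a$ is a combination of the $a_i$, $i\in I$, with positive coefficients, then $P_a$ equals $P_I:=\bigcap_{i\in I}P_{a_i}$. Each $f_i$ with $i\in I$ is a $P_I$-eigenvector. Hence the set $\{y:a\in Q(y)\}$ is open and $P_a$-stable.

The next lemma belongs to the theory of moment polytopes of $B$-orbit closures [GS]. We include a proof because we need it for irrational $a$.

**Lemma 2.1.** *If $m(y)=a\in\mathfrak a$, then $a\in Q(y)$.*

*Proof.* Write $a=\sum_{j=1}^r c_j\lambda_j$ with $c_j>0$ and $\lambda_j$ dominant weights. Take $|\hat y|=1$ and highest weight vectors $v_j\in V_{\lambda_j}$ with $|v_j|^2=c_j$. Then $z=(\hat y,v_1,\dots,v_r)\in E\oplus\bigoplus V_{\lambda_j}$ satisfies $\langle\eta z,z\rangle=0$ for all $\eta\in\mathfrak p$.

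Let $\Gamma\subset\mathbb R^{r+1}$ be the cone spanned by the multidegrees of the multihomogeneous $G$-invariants that do not vanish at $z$. It is finitely generated, because the ring of invariants is.

If such an invariant $F$ has multidegree $(d,n_1,\dots,n_r)$, then $F(-,v_1,\dots,v_r)\in\mathbb C[E]^U$ has degree $d$ and weight $\sum n_j\lambda_j$. So some monomial in the $f_i$ of this degree and weight is nonzero at $\hat y$. Thus $(d,n)\mapsto(d,\sum n_j\lambda_j)$ maps $\Gamma$ into the cone over $\{1\}\times Q(y)$. It therefore suffices to show that $c=(1,c_1,\dots,c_r)$ lies in $\Gamma$.

Suppose not. Choose $\tau\in\mathbb R^{r+1}$ with $\tau\le0$ on $\Gamma$ and $\tau\cdot c>0$, and let $\tau$ act by scalars on the $r+1$ summands. Every invariant is bounded on $\{e^{s\tau}z:s\ge0\}$.

For $\eta\in\mathfrak p$, the function $u\mapsto|e^{u(\eta+s\tau)}z|^2$ is convex, with derivative $2s\,\tau\cdot c$ at $0$. Since $G=K\exp\mathfrak p$, all vectors in $Ge^{s\tau}z$ have squared norm at least $2s\,\tau\cdot c$.

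Let $z_s$ be a shortest vector in the closure of this orbit, and let $z_\infty$ be a limit point of $z_s/|z_s|$ as $s\to\infty$. Then $\langle\eta z_\infty,z_\infty\rangle=0$ for all $\eta$. By convexity, $z_\infty$ is shortest in its orbit. But all homogeneous invariants of positive degree vanish at $z_\infty$, so $0\in\overline{Gz_\infty}$. This is a contradiction. ∎

Fix $x\in\mathbb P(E)$ and put
$$C=\{g*a:\ g\in G,\ a\in Q(g^{-1}x)\}\subset\mathfrak p .$$
Sets of this kind also arise in Hirai's convex analysis of Kempf–Ness functions [Hi].

**Proposition 2.2.** *$C$ is weakly contractible.*

*Proof.* Define $\Phi:G/K\to\mathfrak p$ by $\Phi(gK)=g*m(g^{-1}x)$. We may choose the representative $g$ so that $m(g^{-1}x)\in\mathfrak a$, so Lemma 2.1 shows that $\Phi$ takes values in $C$. Since $G/K$ is contractible, it suffices to prove that $\Phi:G/K\to C$ is a weak equivalence.

For $a\in\mathfrak a$, put $O=Ka$ and
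$$N=\{kb:\ k\in K,\ b\in\mathfrak a,\ |b-a|<\varepsilon\}=\{\xi:\operatorname{dist}(\xi,O)<\varepsilon\}.$$
For all sufficiently small $\varepsilon$, depending on $a$, the following hold.

1. Every wall of $\mathfrak a$, and every polytope $\operatorname{conv}\{a_i:i\in I\}$, at distance less than $\varepsilon$ from $a$ contains $a$.
2. If $|m(y)-a|<\varepsilon$, then $a\in Q(y)$.

Condition 2 follows from Lemma 2.1, the openness of $\{y:a\in Q(y)\}$, and the compactness of $\mathbb P(E)$.

These sets $C\cap N$ form an open cover of $C$ in which the intersection of two members is a union of members. By McCord's theorem [Mc, Theorem 6], it suffices to show that each map $\Phi^{-1}(N)\to C\cap N$ is a weak equivalence.

*Step 1.* By condition 1, $r(kb)=ka$ defines a $G$-equivariant retraction $r:N\to O$. The point $r(\xi)$ is a nearest point of $O$ to $\xi$. If $b\in Q(g^{-1}x)$ and $|b-a|<\varepsilon$, then $a\in Q(g^{-1}x)$, again by condition 1. Hence the homotopy $g*b\mapsto g*((1-s)b+sa)$ shows that $r:C\cap N\to C\cap O$ is a homotopy equivalence.

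*Step 2.* Put
$$Y=\{(gK,u)\in G/K\times O:\ |m(g^{-1}x)-g^{-1}*u|<\varepsilon\}.$$
Choosing the representative $g$ with $g^{-1}*u=a$, we see from condition 2 that $Y\subset G/K\times(C\cap O)$.

The projection $Y\to\Phi^{-1}(N)$ has the section $j(p)=(p,r\Phi(p))$. We claim that $j$ is a homotopy equivalence. Put $\xi=m(g^{-1}x)$, $\eta=g^{-1}*u$ and $\xi_s=(1-s)\eta+s\xi$. Then
$$|\xi-r(\xi_s)|\le|\xi-\xi_s|+|\xi_s-\eta|=|\xi-\eta|<\varepsilon .$$
So $(gK,u)\mapsto(gK,g*r(\xi_s))$ is a deformation retraction of $Y$ onto the image of $j$.

*Step 3.* We show that the projection $\mathrm{pr}_2:Y\to C\cap O$ is a weak equivalence. Let $u=h*a\in C$, and write $a=\sum t_ia_i$ as a convex combination with $f_i(h^{-1}x)\ne0$ whenever $t_i>0$. Define
$$\psi_u(gK)=\log|g^{-1}\hat x|+\sum_i\frac{t_i}{d_i}\log|g^{-1}hf_i| .$$
This function is convex along each geodesic $ge^{s\eta}K$, since logarithms of sums of exponentials are convex. It is bounded below, because
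$$|f_i(h^{-1}\hat x)|\le\text{const}\cdot|g^{-1}hf_i|\,|g^{-1}\hat x|^{d_i}.$$
If we identify $T_{gK}(G/K)$ with $\mathfrak p$ by means of $g$, its gradient is
$$\nabla\psi_u=m(g^{-1}x)-g^{-1}*u .$$

This field is bounded and depends smoothly on $(gK,u)$. So $-\nabla\psi_u$ defines a global flow on $G/K\times(C\cap O)$ that fixes $u$. By convexity, $|\nabla\psi_u|$ does not increase along a trajectory. Since $\psi_u$ is bounded below, $|\nabla\psi_u|$ tends to $0$.

Thus the open set $Y$ is forward invariant, and every trajectory enters it. Every compact set therefore flows into $Y$ in finite time. So the inclusion $Y\subset G/K\times(C\cap O)$ is a weak equivalence, and hence so is $\mathrm{pr}_2$.

Since $r\Phi=\mathrm{pr}_2\,j$, the three steps prove the proposition. ∎

Put $\varphi_I(g)=f_I(g^{-1}\hat x)$ and
$$\Omega_I=\{gP_I\in G/P_I:\ \varphi_I(g)\ne0\}.$$
This is the nonvanishing locus of a section of an ample bundle on $G/P_I$. It is therefore smooth and affine, possibly empty. For $I\subset J$ there is a projection $\Omega_J\to\Omega_I$.

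**Proposition 2.3.** *The complex $\operatorname{Tot}_I C^*_{\rm sing}(\Omega_I;\mathbb C)$ has cohomology $\mathbb C$, in degree $0$, given by the constants.*

*Proof.* Let $\Delta$ be the simplex on $\{1,\dots,k\}$, and put $a(t)=\sum t_ia_i$. Define
$$\widehat C=\{(t,\,g*a(t)):\ f_i(g^{-1}x)\ne0\text{ whenever }t_i>0\}\subset\Delta\times\mathfrak p .$$
The fibres of $\widehat C\to C$ are nonempty compact convex subsets of $\Delta$.

These fibres vary lower semicontinuously. To see this, let $\xi_n\to\xi$ in $C$, and let $t$ lie over $\xi$. After passing to a subsequence, we can write $\xi_n=k_nb_n$ with $k_n\to k_\infty$ in $K$ and $b_n\to a(t)$, and assume that $J=\{i:f_i(k_n^{-1}x)\ne0\}$ is constant. Then $J$ contains the support of $t$, and $b_n\in a(\Delta_J)$, where $\Delta_J$ is the face spanned by $J$. An affine surjection of polytopes is open. So there are $t_n\in\Delta_J$ with $a(t_n)=b_n$ and $t_n\to t$, as required.

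Michael's selection theorem [Mi] now gives a continuous section of $\widehat C\to C$. Linear homotopy in the fibres shows that $\widehat C\simeq C$. By Proposition 2.2, $\widehat C$ is acyclic.

The open sets $\{t_i>0\}$ cover $\widehat C$. Let $\widehat C_I$ denote their intersections. The maps
$$\widehat C_I\to\Omega_I,\qquad (t,g*a(t))\mapsto gP_I,$$
are compatible with inclusions $I\subset J$. Each is a homotopy equivalence, as one sees by moving $t$ linearly to the barycentre of $\Delta_I$. The Mayer–Vietoris double complex of the cover finishes the proof. ∎

## 3. Proof of Theorem 3

The first lemma is standard; compare [CD].

**Lemma 3.1.** *The complex $\mathrm{BGG}(M)$ is homotopy equivalent, naturally in $M$, to the relative Lie algebra cochain complex $C^*(\mathfrak g,\mathfrak b;V^*\otimes M)$.*

*Proof.* The latter is $\operatorname{Hom}_{\mathfrak g}(\mathcal D,M)$, where $(\mathcal D,\partial)$ is the standard resolution of $V$:
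$$\mathcal D_q=U(\mathfrak g)\otimes_{U(\mathfrak b)}\big(\textstyle\bigwedge^q(\mathfrak g/\mathfrak b)\otimes V\big).$$
Write $\mathcal D=\mathcal D'\oplus\mathcal D''$, where $\mathcal D'$ is the summand with the generalized central character of $V$. Then $\mathcal D'$ is the BGG resolution [BGG; RC]. We show that $\mathcal D''$ is contractible.

Identify $\mathfrak g/\mathfrak b$ with $\mathfrak n^*$, where $\mathfrak n=\operatorname{Lie}U$. The coboundary of $C^*(\mathfrak n;V)$ is $\mathfrak b$-linear, so it induces a $\mathfrak g$-linear map $h:\mathcal D_q\to\mathcal D_{q+1}$.

With the usual signs, $\Box=\partial h+h\partial$ induces Kostant's Laplacian on $\mathcal D/\mathfrak n^-\mathcal D$. This is invertible on all weight spaces with weight outside $W\cdot\lambda$ [Ko, §5], and so on $\mathcal D''/\mathfrak n^-\mathcal D''$. The weights of $\mathcal D''$ are bounded above, so $\Box$ is surjective on $\mathcal D''$. The weight spaces are finite dimensional, so it is bijective. Then $h\Box^{-1}$ contracts $\mathcal D''$. ∎

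**Lemma 3.2.** *Let $\mathfrak g$ act on $\mathbb C[G][\varphi_I^{-1}]$ by right differentiation. Then the natural map*
$$V^*=\operatorname{Hom}_G(V,\mathbb C[G])\longrightarrow\operatorname{Tot}_I\mathrm{BGG}\big(\mathbb C[G][\varphi_I^{-1}]\big)$$
*is a quasi-isomorphism.*

*Proof.* Regard elements of $V^*\otimes\mathbb C[G][\varphi_I^{-1}]$ as $V^*$-valued functions $F$. The substitution $F(g)\mapsto gF(g)$ turns the diagonal action of $\mathfrak g$ into right differentiation alone. So Lemma 3.1 replaces the $I$-th complex by $V^*$ tensored with the complex of global algebraic forms on the preimage $\widetilde\Omega_I\subset G/B$ of $\Omega_I$.

The map $\widetilde\Omega_I\to\Omega_I$ is Zariski locally trivial. Its fibre is a flag variety, which has only constant functions and no nonzero regular forms of positive degree. Hence $\widetilde\Omega_I$ and $\Omega_I$ have the same global algebraic forms.

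Since $\Omega_I$ is smooth and affine, these forms compute its singular cohomology, by Grothendieck's comparison theorem. The comparison is given by integration over smooth simplices, so it is natural in $I$. Now apply Proposition 2.3. ∎

Write $\mathcal K(\mathcal F)=\operatorname{Tot}_I\mathrm{BGG}(\Gamma(X_I,\mathcal F))$.

**Lemma 3.3.** *The functor $\mathcal K$ is exact on equivariant quasi-coherent sheaves.*

*Proof.* Left exactness is clear. Let $\mathcal F\to\mathcal F''$ be surjective, and let $s\in\Gamma(X_I,\mathcal F'')^{(\nu)}$. Put $f=f_I$ and $d=\deg f$.

Since $X_I$ is affine, for large $n$ the section $f^ns$ extends to an element $s'$ of the image of
$$\Gamma(X,\mathcal F(nd))\to\Gamma(X,\mathcal F''(nd)).$$
The finitely many equations saying that $s'$ is a $\mathfrak b$-eigenvector hold on $X_I$. After multiplying by a further power of $f$, they hold on $X$. By complete reducibility of rational $G$-modules, $s'$ lifts to an eigenvector of the same weight. Dividing by the power of $f$ gives a lift of $s$. ∎

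*Proof of Theorem 3.* Put
$$T^n(\mathcal F)=\operatorname{Hom}_G(V,H^n(X,\mathcal F)),\qquad T'^n(\mathcal F)=H^n(\mathcal K(\mathcal F)).$$
Both are cohomological $\delta$-functors that commute with filtered colimits. Restriction of sections gives a natural map $T^0\to T'^0$.

Call $\mathcal F$ *good* if this map is bijective for $\mathcal F$ and $T^n(\mathcal F)=T'^n(\mathcal F)=0$ for $n>0$. Good sheaves are closed under extensions, direct sums and filtered colimits. It suffices to embed every $\mathcal F$ in a good sheaf, since a resolution by good sheaves then computes both functors.

Define $p,q:G\times X\to X$ by $p(g,x)=x$ and $q(g,x)=g^{-1}x$. Let $h\in G$ act by $(g,x)\mapsto(gh^{-1},x)$. Then $p$ is invariant and flat, while $q$ is equivariant and affine. So $\operatorname{Ind}=q_*p^*$ is an exact functor from quasi-coherent sheaves to equivariant ones, and it commutes with colimits. An equivariant sheaf $\mathcal F$ embeds in $q_*q^*\mathcal F\cong\operatorname{Ind}\mathcal F$.

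Every quasi-coherent sheaf on $X$ embeds in a direct sum of injective hulls of residue fields of scheme points [Ha, II.7]. Each hull is a union of finite iterated extensions of its residue field. It therefore suffices to show that $\operatorname{Ind}(x_*\kappa)$ is good for each point $x:\operatorname{Spec}\kappa\to X$ with residue field $\kappa$.

This sheaf is the direct image of the structure sheaf under the affine map $G_\kappa\to X$, $g\mapsto g^{-1}x$. It has no higher cohomology. Its global sections are $\kappa[G]$, and its sections over $X_I$ are $\kappa[G][\varphi_I^{-1}]$. So its goodness is exactly Lemma 3.2 over the field $\kappa$.

That statement can be checked after extending scalars to $\bar\kappa$. The field $\bar\kappa$ is abstractly isomorphic to $\mathbb C$, and all our hypotheses on $G,B,E,f_i,V$ are preserved by extension of scalars. So Lemma 3.2 applies. ∎

## 4. Spherical varieties

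Let $X$ be projective and spherical, embedded by $A$ in $\mathbb P(E)$ with $E=H^0(X,A)^*$. Discard the $f_i$ that vanish on $X$, since they contribute nothing to $\mathcal K$. The map $\mathbb C[E]_d\to H^0(X,A^d)$ is surjective for large $d$, hence also surjective on $U$-invariants. Thus $\Pi$ is the convex hull of the remaining $a_i$.

A rational $B$-eigensection $s$ of $A^d$ is determined up to a scalar by $d$ and its weight $\nu$. So for each $B$-stable prime divisor $D$ there is an affine function $l_D$ with $l_D(\nu/d)=\operatorname{ord}_D(s)/d$. It is nonnegative on $\Pi$, and its zero set in $\Pi$ is $\Pi_D$. This shows that $\Pi_D$ is a face.

For a nonempty face $\tau$ of $\Pi$, put
$$X_\tau=X\setminus\bigcup_{D:\ \tau\not\subset\Pi_D}D .$$
If $\tau\subset\tau'$, then $X_{\tau'}\subset X_\tau$. If $\tau(I)$ is the smallest face containing all $a_i$ with $i\in I$, then $X_I=X_{\tau(I)}$.

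**Proposition 4.1.** *For every equivariant quasi-coherent sheaf $\mathcal F$ on $X$, the space $\operatorname{Hom}_G(V_\lambda,H^*(X,\mathcal F))$ is the total cohomology of the double complex*
$$\mathcal I^{p,q}=\bigoplus_{\dim\tau=p}\ \bigoplus_{\ell(w)=q}\Gamma(X_\tau,\mathcal F)^{(w\cdot\lambda)},$$
*whose differentials are the cellular coboundary and the BGG differential.*

*Proof.* Consider covariant functors from the poset of nonempty faces to vector spaces. Let $R_\sigma(\tau)$ be $\mathbb C$ if $\sigma\subset\tau$ and $0$ otherwise. Then $\operatorname{Hom}(R_\sigma,M)=M(\sigma)$, so $R_\sigma$ is projective.

The constant functor $\mathbb C$ has two projective resolutions:

* $\tau\mapsto$ the cellular chains of $\tau$, with terms $\bigoplus_{\dim\sigma=p}R_\sigma$;
* $\tau\mapsto$ the chains of the simplex on $\{i:a_i\in\tau\}$, with terms $\bigoplus_{|I|=p+1}R_{\tau(I)}$.

They are therefore homotopy equivalent. Apply $\operatorname{Hom}(-,M)$ with $M(\tau)=\mathrm{BGG}(\Gamma(X_\tau,\mathcal F))$. The first resolution gives the stated complex, and the second gives $\mathcal K(\mathcal F)$. Now use Theorem 3. ∎

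If $\mathcal F$ is a vector bundle, an eigensection is determined by its value at $x_0$. Each summand then has dimension at most $\operatorname{rank}\mathcal F$, so the complex is finite dimensional.

*Proof of Theorem 1.* Take $\mathcal F=L$, and normalize the $s_w$ to have the same value at $x_0$. By normality, $s_w$ is regular on $X_\tau$ exactly when none of its polar divisors $D$ satisfies $\tau\subset\Pi_D$. This says that $\tau\not\subset Z_w$. So the part of the double complex indexed by $w$ is $C^*(\Pi,Z_w)$ if $w\in W(L,\lambda)$, and is zero otherwise.

For $w\to w'$, the section $\theta_{w,w'}s_w$ is a multiple of $s_{w'}$, or zero if $w'\notin W(L,\lambda)$. For $u\in U(\mathfrak h)$ and a section $s$ regular at $x_0$, we have $(us)(x_0)=\chi(u)s(x_0)$. Evaluating at $x_0$ gives
$$\theta_{w,w'}s_w=c(w,w')\,s_{w'}.\tag{2}$$
Hence (1) is well defined. Regular differential operators create no new polar divisors, so $c(w,w')\ne0$ implies $Z_{w'}\subset Z_w$. The total complex in Proposition 4.1 is therefore $\mathcal I$. ∎

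*Proof of Corollary 2.* Part (a) follows from the spectral sequence of the filtration of $\mathcal I$ by $\ell(w)$.

For (b), suppose $c(w,w')\ne0$ with $w'=s_\beta w$. Then $s_{w'}/s_w$ has weight $-m\beta$ for some $m>0$.

Every nonzero $G$-invariant valuation $v$ of $\mathbb C(X)$ is proportional to the order along a $G$-stable divisor in some smooth embedding of $G/H$ [Ti]. The bundle $L|_{G/H}$ extends equivariantly to that embedding. The vector fields from $\mathfrak g$ are tangent to the divisor, so they do not lower orders along it. By (2), $v(s_{w'}/s_w)\ge0$.

Hence $\langle v,\beta\rangle\le0$ for all $v$. By the definition of spherical roots, $\beta$ lies in the cone they span. Under the hypothesis of (b), all $c(w,w')$ therefore vanish. ∎

**Arbitrary spherical varieties.** Let $X$ be any spherical variety. Equivariant completion, the equivariant Chow lemma and equivariant resolution give a proper birational $G$-map $\pi:X'\to X$ and an open embedding $j:X'\to\overline X$. Here $\overline X$ is smooth, projective and spherical, and $\overline X\setminus X'$ is a divisor.

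Spherical varieties have rational singularities [Ti], and $j$ is affine. Therefore
$$H^*(X,L)=H^*(\overline X,j_*\pi^*L).$$
Apply Proposition 4.1 to $j_*\pi^*L$. The proof above shows that **Theorem 1 and Corollary 2 hold for $X$**, with $\Pi$ a moment polytope of $\overline X$ and with $Z_w$ formed from the polar divisors of $s_w$ that meet $X'$. The same reduction applies to vector bundles.

## 5. Complete quadrics and split symmetric varieties

Let $G$ be semisimple and simply connected, with weight lattice $\Lambda$. Let $\sigma$ be the Chevalley involution, with $\sigma(E_\alpha)=-F_\alpha$. Let $X$ be the wonderful compactification of $G_{\rm ad}/G_{\rm ad}^\sigma$. For $G=SL_n$ this is the variety of complete quadrics in $\mathbb P^{n-1}$.

We use the following standard description [DP; T3]. The line bundles on $X$ are the $L_\mu$ with $\mu\in2\Lambda$. The $B$-stable prime divisors are $X_\alpha$ and $D_\alpha$, for $\alpha\in S$. The divisor $X_\alpha$ is cut out by an invariant section of $L_{2\alpha}$. The divisor $D_\alpha$ is cut out by an eigensection of $L_{2\omega_\alpha}$ of weight $2\omega_\alpha$.

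Consequently $w\in W(L_\mu,\lambda)$ exactly when
$$\mu-w\cdot\lambda=2\sum_{\alpha\in S}n_\alpha(w)\,\alpha\qquad\text{with all }n_\alpha(w)\in\mathbb Z .$$
In that case
$$\operatorname{div}s_w=\sum_\alpha n_\alpha(w)X_\alpha+\tfrac12\sum_\alpha\langle w\cdot\lambda,\alpha^\vee\rangle D_\alpha .$$
The poles along the $X_\alpha$ and the $D_\alpha$ are indexed, respectively, by
$$\operatorname{Neg}(w)=\{\alpha:n_\alpha(w)<0\},\qquad\operatorname{Des}(w)=\{\alpha:\ell(s_\alpha w)<\ell(w)\}.$$
Fix a total order on $S$.

**Theorem 4.** *The multiplicity of $V_\lambda$ in $H^n(X,L_\mu)$ is the $n$-th Betti number of the following complex. Its basis consists of the pairs $(w,J)$ with*
$$w\in W(L_\mu,\lambda),\qquad\operatorname{Des}(w)\subset J\subset\operatorname{Neg}(w).$$
*The pair $(w,J)$ has degree $\ell(w)+|J|$, and*
$$d(w,J)=\sum_{\alpha\notin J}(-1)^{\#\{\gamma\in J:\,\gamma<\alpha\}}(w,J\cup\{\alpha\})+(-1)^{|J|}\sum_{w\to w'}\epsilon(w,w')\,(w',J),$$
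*where pairs outside the basis are read as zero.*

In particular, the multiplicity is constant on each part of a finite partition of the pairs $(\mu,\lambda)$ by linear inequalities and congruences.

To prove the theorem we evaluate (1). For $k\ge1$ put $b(k)=((k-1)!!)^2$, with $0!!=1$. For regular $\nu\in\Lambda$ put
$$\mathsf N(\nu)=\prod_{\gamma>0,\ \langle\nu,\gamma^\vee\rangle<0}b(-\langle\nu,\gamma^\vee\rangle).$$

**Lemma 5.1.** *If $w\to w'$ in $W(L_\mu,\lambda)$, then*
$$c(w,w')=\frac{\mathsf N(w'(\lambda+\rho))}{\mathsf N(w(\lambda+\rho))}.$$

*Proof.* Write $w'=s_\beta w$ and $m=\langle w(\lambda+\rho),\beta^\vee\rangle>0$. Since $m\beta=w\cdot\lambda-w'\cdot\lambda$ lies in $2\mathbb ZS$, the integer $m$ is even. Fix $\beta$ and $m$, and consider the hyperplane
$$\mathcal H=\{\nu\in\mathfrak t^*:\langle\nu,\beta^\vee\rangle=m\}.$$
We show that the two sides are the values at $w(\lambda+\rho)$ of two polynomials on $\mathcal H$, and then that these polynomials coincide.

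*The left side.* Here $\mathfrak h=\mathfrak g^\sigma$ and $\mathfrak g=\mathfrak h\oplus\mathfrak b$. Also $\chi|_{\mathfrak h}=0$, because a power of $L_\mu$ is a combination of the $X_\alpha$. The Verma module of highest weight $\nu-\rho$, with generator $v_\nu$, has a unique $\mathfrak h$-invariant functional $\phi_\nu$ with $\phi_\nu(v_\nu)=1$.

By Shapovalov's theorem [Hu, §4.12], there is a polynomial map $\Theta:\mathcal H\to U(\mathfrak n^-)_{-m\beta}$ such that $\Theta(\nu)v_\nu$ is a singular vector. It is normalized so that its image in the commutative algebra $U(\mathfrak n^-/[\mathfrak n^-,\mathfrak n^-])$ is a monomial in the $F_\alpha$ with coefficient $1$.

The element $\theta_{w,w'}$ has the same normalization, and singular vectors of a given weight in a Verma module are proportional. So $\theta_{w,w'}=\Theta(w(\lambda+\rho))$. Thus $c(w,w')$ is the value at $w(\lambda+\rho)$ of the polynomial
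$$p(\nu)=\phi_\nu(\Theta(\nu)v_\nu).$$

*The right side.* The positive roots $\gamma\ne\beta$ with $s_\beta\gamma<0$ fall into pairs $\{\gamma,\gamma'\}$, where $\gamma'=-s_\beta\gamma$. For $\nu\in\mathcal H$ put $y=\langle\nu,\gamma^\vee\rangle$ and $y'=\langle\nu,\gamma'^\vee\rangle$. Then $y+y'=m\langle\beta,\gamma^\vee\rangle$ is a positive even constant. Define
$$q(\nu)=b(m)\prod_{\{\gamma,\gamma'\}}\ \prod_{j=1}^{m\langle\beta,\gamma^\vee\rangle/2}(y-2j+1)^2 .$$
The inner product is unchanged when $y$ and $y'$ are exchanged.

Let $\nu\in\mathcal H$ be any regular integral weight, lying in the chamber of $u\in W$, and suppose $u\to s_\beta u$. We claim that
$$\mathsf N(s_\beta\nu)/\mathsf N(\nu)=q(\nu).\tag{3}$$

The length of $u$ counts the positive coroots that are negative on $\nu$. The positive roots that remain positive under $s_\beta$ are permuted by it, so they change neither the length nor $\mathsf N$. The root $\beta$ adds $1$ to the length and contributes the factor $b(m)$.

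On a pair, the values $(y,y')$ become $(-y',-y)$. If both $y$ and $y'$ were positive, this would add $2$ to the length. They cannot both be negative. Since the total increase is $1$, each pair has opposite signs, say $y>0>y'$. It then contributes
$$b(y)/b(-y')=\big((y-1)(y-3)\cdots(1-y')\big)^2 .$$
This proves (3).

*Comparison.* Let $\alpha$ be simple and $k=\langle\nu,\alpha^\vee\rangle$. Since $E_\alpha-F_\alpha\in\mathfrak h$,
$$\phi_\nu(F_\alpha^{j+1}v_\nu)=j(k-j)\,\phi_\nu(F_\alpha^{j-1}v_\nu).$$
For even $k>0$ this gives $\phi_\nu(F_\alpha^kv_\nu)=b(k)$. By uniqueness, $\phi_\nu$ restricts to $b(k)\phi_{s_\alpha\nu}$ on the Verma submodule generated by $F_\alpha^kv_\nu$.

Now let $\zeta\in2\Lambda$ be regular dominant, and form the elements $\theta_u$ for the highest weight $\zeta-\rho$. Iterating along a reduced word gives
$$\phi_\zeta(\theta_uv_\zeta)=\mathsf N(u\zeta)\qquad\text{for all }u\in W.$$

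Choose $u$ such that $\alpha=u^{-1}\beta$ is simple. Then $u\to us_\alpha=s_\beta u$. If $\langle\zeta,\alpha^\vee\rangle=m$, then $\theta_{s_\beta u}=\Theta(u\zeta)\theta_u$, and so
$$p(u\zeta)=\mathsf N(s_\beta u\zeta)/\mathsf N(u\zeta)=q(u\zeta).$$
These points $u\zeta$ are Zariski dense in $\mathcal H$, so $p=q$. Applying (3) at $\nu=w(\lambda+\rho)$ proves the lemma. ∎

*Proof of Theorem 4.* Replace $s_w$ by $\mathsf N(w(\lambda+\rho))s_w$. By Lemma 5.1, all the coefficients $c(w,w')$ in Theorem 1 become $1$.

For a very ample $L_a$, the weight $a$ is regular dominant, and
$$\Pi=\{\xi\text{ dominant}:\ a-\xi\in\mathbb R_{\ge0}S\}.$$
The face $\Pi_{D_\alpha}$ is given by $\langle\xi,\alpha^\vee\rangle=0$. The face $\Pi_{X_\alpha}$ is given by the vanishing of the coefficient of $\alpha$ in $a-\xi$. These two faces are disjoint, because $\langle\xi,\alpha^\vee\rangle\ge\langle a,\alpha^\vee\rangle>0$ on the second.

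Each vertex of $\Pi$ therefore lies on exactly one face from each of these $|S|$ pairs. All choices occur: for $J\subset S$, the average of the orbit $W_Ja$ lies on $\Pi_{D_\alpha}$ for $\alpha\in J$ and on $\Pi_{X_\alpha}$ for $\alpha\notin J$. So $\Pi$ is combinatorially a cube, with these pairs as opposite facets.

It follows that $C^*(\Pi,Z_w)=\bigotimes_\alpha C_\alpha(w)$, where $C_\alpha(w)$ has the following basis:

* $e_\alpha$ in degree $1$;
* $p_\alpha$ in degree $0$, if $\alpha\notin\operatorname{Des}(w)$, with $dp_\alpha=e_\alpha$;
* $q_\alpha$ in degree $0$, if $\alpha\notin\operatorname{Neg}(w)$, with $dq_\alpha=-e_\alpha$.

Whenever $\alpha\notin\operatorname{Neg}(w)$, divide $C_\alpha(w)$ by the acyclic subcomplex spanned by $q_\alpha$ and $e_\alpha$. These quotients are compatible with the arrows $w\to w'$, because $\operatorname{Neg}(w')\subset\operatorname{Neg}(w)$. They do not change the cohomology for any $w$, so they do not change the total cohomology.

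The quotient has a basis of tensors with factor $e_\alpha$ for $\alpha\in J$ and $p_\alpha$ for $\alpha\notin J$, where $\operatorname{Des}(w)\subset J\subset\operatorname{Neg}(w)$. This is the stated complex. ∎

**Example.** For complete conics, take $\mu=-10\omega_1+6\omega_2$ and $\lambda=\omega_2$. Then $W(L_\mu,\lambda)=\{s_1,s_1s_2\}$, with $(n_1,n_2)=(-2,0)$ and $(-1,1)$ respectively. The complex has two generators, $(s_1,\{\alpha_1\})$ in degree $2$ and $(s_1s_2,\{\alpha_1\})$ in degree $3$, and they cancel. So the inequalities of Corollary 2(a) can be strict, and the differentials in Theorem 1 cannot be omitted.

The parity condition on $m$ in Lemma 5.1 also governs the incidence numbers of Schubert cells in real flag manifolds [Koc]. See [CS] for a related link with representation theory.
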